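\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem*{mainthmA}{Theorem A}
\newtheorem*{mainthmB}{Theorem B}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aff}{\mathrm{Aff}}

\begin{document}
\title{Isomorphisms of stable corona algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that every automorphism of the Calkin algebra preserves the Fredholm index, which answers a question of Brown, Douglas and Fillmore.
Also, we prove that the stable corona of a separable nuclear C$^*$-algebra determines its monoid of countably generated Hilbert modules.
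Moreover, we deduce that stable classifiable C$^*$-algebras and stable AF algebras are determined by their coronas, which answers a question of Sakai for these classes.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a separable C$^*$-algebra and $\K$ the algebra of compact operators on $\ell^2$. The \textit{stable corona} of $A$ is the quotient
$Q_A:=M(A\otimes\K)/(A\otimes\K)$, so that $Q_{\mathbb{C}}$ is the Calkin algebra.
Which isomorphisms exist between such algebras depends on the axioms of set theory; see the survey \cite{FGVV}.
In this paper, we obtain restrictions on these isomorphisms that need no additional axioms, and apply them to two old questions.

Brown, Douglas and Fillmore \cite{BDF} asked whether some automorphism of the Calkin algebra sends the unilateral shift to its adjoint, or equivalently, reverses the Fredholm index.
Phillips and Weaver \cite{PW} constructed outer automorphisms from the continuum hypothesis, but these preserve the index.
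Farah \cite{F1} proved that all automorphisms are inner under the open colouring axiom.
This left the possibility that an index reversing automorphism exists in some other model of ZFC.
The commutative analogue does exist: Brian \cite{Br} showed that under the continuum hypothesis the shift on $\mathcal{P}(\mathbb{N})/\mathrm{Fin}$ is conjugate to its inverse.

Sakai \cite{Sak} asked whether a simple separable non-unital C$^*$-algebra can be recovered from its corona, and Elliott \cite{Ell1} treated matroid algebras.
Since $A$ and $(1-p)A(1-p)$ have the same corona for a projection $p\in A$, we consider the question for stable algebras.
Under forcing axioms there are strong rigidity theorems due to McKenney and Vignati \cite{MV} and Vignati \cite{Vig}.
In ZFC, $Q_A$ clearly remembers the groups $K_*(A)$. Farah \cite{F2} used property (T) to distinguish $Q_{\mathbb{C}}$ from $Q_{\mathcal{O}_\infty}$, and Farah and Szab\'o \cite{FS} showed that coronas detect absorption of strongly self-absorbing algebras.
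To our knowledge, it was not known in ZFC whether $Q_A$ remembers the order on $K_0(A)$ or the cone of traces.

Our use of projections to recover traces echoes an idea in Nawata's study \cite{Na} of the Razak-Jacelon algebra $\mathcal{W}$.
There are no non-zero projections in $\mathcal{W}$, but there are many in its central sequence algebra modulo the annihilator of $\mathcal{W}$.
Nawata compares these projections with the help of the Elliott-Kucerovsky absorption theorem, and thereby turns the trace into $K$-theoretic information.
We likewise let projections in a sequence algebra carry information that seems to be lost in the given algebra.
Our sequence algebra $N(A)$ lies inside the annihilator of $A\otimes\K$, and its projections come from property (T) instead of UHF-stability.
The absorption theorem shows that $N(A)$ depends only on $Q_A$, and a comparison of projections in $N(A)$ recovers the Hilbert $A$-modules.
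The Kazhdan projection that we use goes back to Wassermann \cite{Was} and to Higson, Lafforgue and Skandalis \cite{HLS}.
Multiplicities of representations of property (T) groups were used as invariants of extensions by Manuilov and Thomsen \cite{MT}.

Section \ref{sec:Pre} fixes notation and recalls known results.
Section \ref{sec:Index} deals with the Calkin algebra.
In Section \ref{sec:Lift}, we lift isomorphisms of coronas to completely positive maps on separable subalgebras (Proposition \ref{pro:lift}).
Section \ref{sec:Sequence} introduces $N(A)$ and compares its projections (Proposition \ref{pro:standard}).
In Section \ref{sec:Modules}, we show for all separable nuclear C$^*$-algebras that an isomorphism of stable coronas induces an isomorphism of the monoids of countably generated Hilbert modules, compatibly with $K_0$ (Theorem \ref{thm:monoid}).
Section \ref{sec:Rigidity} contains the applications to Sakai's question.
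We call a C$^*$-algebra \textit{classifiable} if it is simple, separable, nuclear and $\mathcal{Z}$-stable and satisfies the UCT.
Our main results are the following theorems of ZFC.

\begin{mainthmA}
Every unital endomorphism of the Calkin algebra acts on $K_1(Q_{\mathbb{C}})\cong\mathbb{Z}$ as multiplication by a non-negative integer.
In particular, every automorphism preserves the Fredholm index, and none sends the unilateral shift to its adjoint.
\end{mainthmA}

\begin{mainthmB}
Suppose that $A$ and $B$ are both classifiable, or both separable AF algebras. Then $Q_A\cong Q_B$ if and only if $A\otimes\K\cong B\otimes\K$.
\end{mainthmB}

For example, by \cite{Rie} two irrational rotation algebras have isomorphic stable coronas exactly when their angles lie in one $GL_2(\mathbb{Z})$-orbit.
We do not settle Sakai's question for arbitrary simple C$^*$-algebras (see Question \ref{que:general}).

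\section{Preliminaries}\label{sec:Pre}

General references for this section are \cite{Bla} and \cite{BO}.

\subsection{Notation}
The letters $A$ and $B$ denote non-zero separable C$^*$-algebras, and $\otimes$ denotes the minimal tensor product.
We write $\M_n$ for the $n\times n$ matrices and $s$ for the unilateral shift on $\ell^2$.
Put $M_A:=M(A\otimes\K)$. This is the algebra of adjointable operators on the Hilbert module $\ell^2\otimes A$, and we call the elements of $A\otimes\K$ and of its matrix algebras \textit{compact}.
The quotient map $M_A\to Q_A$ and its matrix amplifications are denoted by $q$. We regard $\B(\ell^2)$ as a unital subalgebra of $M_A$.

For each separable infinite-dimensional Hilbert space $L$ we fix a unitary $\ell^2\otimes L\cong\ell^2$.
It gives a unital homomorphism $M_A\otimes\B(L)\to M_A$, which we omit from the notation. If $x$ and $y$ are compact, then so is $x\otimes y$.

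Let $V(X)$ be the Murray-von Neumann monoid of a C$^*$-algebra $X$.
Every element of $V(M_A)$ is represented by a projection in $M_A$, and $V(A)$ is the submonoid of classes of compact projections.
By Kasparov's stabilization theorem, $V(M_A)$ is the monoid of isomorphism classes of countably generated Hilbert $A$-modules.

\subsection{Index and essential codimension}
Since $K_*(M_A)=0$, the boundary maps identify $K_0(Q_A)$ with $K_1(A)$ and $K_1(Q_A)$ with $K_0(A)$.
If $x\in M_A\otimes\M_n$ and $q(x)$ is unitary, let $\delta(x)\in K_0(A)$ correspond to $[q(x)]$. We choose the sign so that $\delta(v)=[1-vv^*]$ when $v$ is an isometry.
A unital homomorphism $\Phi:Q_A\to Q_B$ induces $\Phi_0:K_0(A)\to K_0(B)$, and
$$
\Phi_0(\delta(x))=\delta(y)\quad\text{whenever}\quad q(y)=(\Phi\otimes\id)(q(x)).
$$

Two projections $e_0,e_1\in M_A\otimes\M_n$ with compact difference form a Cuntz pair. Its class $[e_0:e_1]\in KK(\mathbb{C},A)=K_0(A)$ is called the \textit{essential codimension}.
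We use two standard properties.
\begin{itemize}
\item[(E1)] If $e_i=1-v_iv_i^*$ for isometries $v_0$ and $v_1$, then $[e_0:e_1]=\delta(v_1^*v_0)$.
\item[(E2)] If $I$ is an ideal of $M_A$ containing $A\otimes\K$, and $e_0,e_1\in I\otimes\M_n$, then the map $K_0(A)\to K_0(I)$ sends $[e_0:e_1]$ to $[e_0]-[e_1]$.
\end{itemize}

\subsection{The Kazhdan projection}
The group $\Gamma:=SL_3(\mathbb{Z})$ has property (T). Hence there is a projection $\mathsf{p}\in C^*(\Gamma)$ which acts in each unitary representation as the projection onto the invariant vectors.

For $k\geq 1$, choose a prime $r_k$ with $2^k<r_k<2^{k+1}$.
The action of $\Gamma$ on the projective plane over $\mathbb{F}_{r_k}$ is doubly transitive.
So the complex functions with sum zero carry an irreducible representation $\pi_k$ of dimension $d_k:=r_k^2+r_k$. We have
$$
d_k<d_{k+1}<16d_k .
$$
We realize $\pi_k$ by real orthogonal matrices on $H_k:=\mathbb{C}^{d_k}$, with standard basis $(\epsilon_i)_i$. Put
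$$
H:=\bigoplus_k H_k,\qquad \pi:=\bigoplus_k\pi_k,\qquad D:=\prod_k\M_{d_k},\qquad D_0:=\bigoplus_k\M_{d_k},
$$
and $\pi_D(g):=(\pi_k(g))_k\in D$.
For a C$^*$-algebra $X$, we regard $X\otimes D$ as a subalgebra of $\prod_k X\otimes\M_{d_k}$ and write $x=(x_k)_k$ for its elements.
Then $X\otimes D_0$ consists of those $x$ with $\|x_k\|\to0$.

By Schur's lemma, the invariant vectors of $\pi\otimes\pi_k$ are the multiples of
$$
\xi_k:=d_k^{-1/2}\sum_{i=1}^{d_k}\epsilon_i\otimes\epsilon_i\in H_k\otimes\mathbb{C}^{d_k}\subset H\otimes\mathbb{C}^{d_k}.
$$
Let $P_k$ be the projection onto $\mathbb{C}\xi_k$. Applying $\pi\otimes\pi_D$ to $\mathsf{p}$ gives
\begin{equation}\label{eq:P}
P:=(P_k)_k\in C^*(\pi(\Gamma))\otimes D\subset\B(H)\otimes D .
\end{equation}

\subsection{Elliott and Kucerovsky's theorem}
Let $E$ be a separable unital C$^*$-algebra. An injective unital homomorphism $\theta:E\to Q_A$ is \textit{purely large} if,
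for each non-compact positive $c\in q^{-1}(\theta(E))$, the algebra $\overline{c(A\otimes\K)c}$ has a stable subalgebra that is full in $A\otimes\K$.

\begin{thm}\label{thm:EK} (Elliott-Kucerovsky \cite[Theorem 6]{EK}) \ \\
Let $\theta:E\to Q_A$ be purely large. Let $\sigma:E\to M_A$ be a unital homomorphism such that $x\mapsto a^*\sigma(x)a$ is a nuclear map into $A\otimes\K$ for every $a\in A\otimes\K$.
Then the sum of extensions $\theta\oplus (q\circ\sigma)$ is unitarily equivalent to $\theta$.
\end{thm}

Note that $E$ need not be nuclear or exact, and that the condition on $\sigma$ is automatic if $A$ is nuclear.

\section{The Fredholm index}\label{sec:Index}

The aim of this section is Theorem A. It rests on the following estimate.

\begin{lem}\label{lem:kernel}
If $T\in\B(\ell^2)\otimes D$ and $T^*T-1\in\K\otimes D$, then there is a constant $C$ such that $\dim\ker T_k\leq Cd_k$ for all $k$.
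\end{lem}
\begin{proof}
Put $c:=T^*T-1$, and choose a finite rank projection $e\in\K$ with $\|c((1-e)\otimes1)\|<1$.
If $T_k\eta=0$ and $(e\otimes1)\eta=0$, then $-\eta=c_k((1-e)\otimes1)\eta$, and so $\eta=0$.
Thus $e\otimes1$ is injective on $\ker T_k$, and we may take for $C$ the rank of $e$.
\end{proof}

\begin{thm}\label{thm:index}
Let $\Phi$ be a unital endomorphism of $Q_{\mathbb{C}}$, acting on $K_1(Q_{\mathbb{C}})$ as multiplication by $m\in\mathbb{Z}$. Then $m\geq0$.
\end{thm}
\begin{proof}
Let $\pi'$ be the direct sum of $kd_k$ copies of $\pi_k$ for every $k$, acting on a Hilbert space $H'$.
The projection $P_k'$ onto the invariant vectors of $\pi'\otimes\pi_k$ has rank $kd_k$. Hence
$$
S_k:=s\otimes P_k'+1\otimes(1-P_k')\in\B(\ell^2\otimes H')\otimes\M_{d_k}
$$
is a Fredholm operator of index $-kd_k$. Recall that we identify $\ell^2\otimes H'$ with $\ell^2$.

Put $\mathcal{Q}:=(\B(\ell^2)\otimes D)/(\K\otimes D)$.
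This algebra contains commuting copies of $Q_{\mathbb{C}}$ and $D$, and evaluation at $k$ gives a homomorphism $\mathrm{ev}_k:\mathcal{Q}\to Q_{\mathbb{C}}\otimes\M_{d_k}$.
Define an isometry $v\in\mathcal{Q}$ and a unitary representation $u$ of $\Gamma$ in $\mathcal{Q}$ by
$$
v:=\Phi(q(s\otimes1))\otimes1,\qquad u(g):=\Phi(q(1\otimes\pi'(g)))\otimes\pi_D(g).
$$
Extend $u$ to $C^*(\Gamma)$. The projection $u(\mathsf{p})$ commutes with $v$, so $w:=vu(\mathsf{p})+1-u(\mathsf{p})$ is an isometry in $\mathcal{Q}$.
The homomorphisms $\mathrm{ev}_k\circ u$ and $(\Phi\otimes\id)\circ q\circ(1\otimes\pi'\otimes\pi_k)$ agree on $\Gamma$, and hence on $\mathsf{p}$. Therefore
$$
\mathrm{ev}_k(w)=(\Phi\otimes\id)(q(S_k)).
$$
Lift $w$ to $T\in\B(\ell^2)\otimes D$. Then $T_k$ is Fredholm of index $-mkd_k$, and $T^*T-1\in\K\otimes D$.
Lemma \ref{lem:kernel} gives $-mkd_k\leq Cd_k$ for every $k$. Hence $m\geq0$.
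\end{proof}

An automorphism has $m=\pm1$, and so $m=1$. This completes the proof of Theorem A.

\section{Completely positive liftings}\label{sec:Lift}

From now until the end of Section \ref{sec:Modules}, $A$ and $B$ are nuclear and $\Phi:Q_A\to Q_B$ is an isomorphism.
If $E\subset M_A$ is a separable unital C$^*$-subalgebra, a \textit{lifting} of $\Phi$ on $E$ is a completely positive map $\psi:E\to M_B$ with $q\circ\psi=\Phi\circ q|_E$.

\begin{pro}\label{pro:lift}
Let $E\subset M_A$ be a separable unital C$^*$-subalgebra, and let $\rho:E\to\B(\ell^2)\subset M_B$ be a faithful unital representation with $\rho(E)\cap\K=\{0\}$.
Then there is a contraction $W\in M_B$ such that
$$
\psi(x):=W^*\rho(x)W
$$
is a lifting of $\Phi$ on $E$. Moreover, $\rho(x)W-W\psi(x)$ is compact for every $x\in E$.
\end{pro}
\begin{proof}
Put $\theta:=\Phi^{-1}\circ q\circ\rho:E\to Q_A$.
If $x\in E$ is positive and non-zero, then $\rho(x)\notin\K$, so $y^*\rho(x)y=1$ for some $y\in\B(\ell^2)$.
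Hence $z^*\theta(x)z=1$ for some $z\in Q_A$. In particular, $\theta$ is injective.

We check that $\theta$ is purely large. Let $c\in q^{-1}(\theta(E))$ be positive and non-compact.
By the above, there is $y\in M_A$ such that $y^*cy-1$ is compact. Replacing $y$ by $ys^n$ for large $n$, we may assume that $\|y^*cy-1\|<1$.
Then $t:=c^{1/2}y(y^*cy)^{-1/2}$ is an isometry. The algebra $t(A\otimes\K)t^*$ is stable, full in $A\otimes\K$, and contained in $\overline{c(A\otimes\K)c}$.

Since $A$ is nuclear, Theorem \ref{thm:EK} applies to the inclusion $E\subset M_A$.
It gives an isometry $v\in Q_A$ with $v^*\theta(x)v=q(x)$ for all $x\in E$.
Let $W\in M_B$ be a contraction lifting $\Phi(v)$. Applying $\Phi$ to this equation shows that $\psi$ is a lifting.
Finally, $q\circ\psi$ is a homomorphism and $q(W)$ is an isometry, so
$$
(\rho(x)W-W\psi(x))^*(\rho(x)W-W\psi(x))=\psi(x^*x)-2\psi(x)^*\psi(x)+\psi(x)^*W^*W\psi(x)
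$$
is compact.
\end{proof}

\section{Projections in the sequence algebra $N(A)$}\label{sec:Sequence}

We now introduce the sequence algebra, show that $\Phi$ acts on it, and determine where $\Phi$ sends its basic projections.

\begin{Def}
For a C$^*$-algebra $X$, let $\G(X)$ be the kernel of the map $X\otimes D\to X\otimes(D/D_0)$. Put
$$
N(A):=\G(M_A)/(M_A\otimes D_0).
$$
\end{Def}

Thus $N(A)$ is a subalgebra of $\prod_k(M_A\otimes\M_{d_k})/\bigoplus_k(M_A\otimes\M_{d_k})$. We write $\langle x\rangle$ for the class of $x\in\G(M_A)$.

\begin{lem}\label{lem:ghost}
(i) If $Y\subset X$, then $\G(Y)=\G(X)\cap(Y\otimes D)$. \ \\
(ii) If $\varphi:X\to Y$ is completely positive, then $(\varphi\otimes\id)(\G(X))\subset\G(Y)$. \ \\
(iii) If $x\in\G(M_A)$ lies in $(A\otimes\K)\otimes D$, then $\|x_k\|\to0$. \ \\
(iv) For every $x\in M_A$ we have $x\otimes P\in\G(M_A)$.
\end{lem}
\begin{proof}
Statements (i) and (ii) follow from the injectivity and functoriality of the minimal tensor product.
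Since $A\otimes\K$ is exact, $\G(A\otimes\K)=(A\otimes\K)\otimes D_0$, and this together with (i) gives (iii).
For compact $c\in\B(H)$ we have $\|(c\otimes1)P_k\|\to0$.
So the image of $P$ in $\B(H)\otimes(D/D_0)$ is annihilated by all such $c\otimes 1$, and is therefore zero. This implies (iv).
\end{proof}

By (iii), $N(A)$ annihilates the constant sequences from $A\otimes\K$. This is the reason why compact errors become invisible in it.

\begin{pro}\label{pro:functor}
There is an isomorphism $\Phi_N:N(A)\to N(B)$ such that
$$
\Phi_N\langle x\rangle=\langle(\psi\otimes\id)(x)\rangle
$$
whenever $\psi$ is a lifting of $\Phi$ on $E$ and $x\in\G(E)$.
The assignment $\Phi\mapsto\Phi_N$ respects identities and composition.
\end{pro}
\begin{proof}
Any countable subset of $\G(M_A)$ lies in $\G(E)$ for some separable unital $E\subset M_A$, and liftings on $E$ exist by Proposition \ref{pro:lift}.
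Let $\psi$ and $\psi'$ be liftings on $E$, and let $x,y\in E\otimes D$. The elements
$$
(\psi\otimes\id)(x)-(\psi'\otimes\id)(x),\qquad
(\psi\otimes\id)(xy)-(\psi\otimes\id)(x)(\psi\otimes\id)(y)
$$
lie in $(B\otimes\K)\otimes D$. This is clear for elementary tensors and follows in general by continuity.
If $x,y\in\G(E)$, these elements also lie in $\G(M_B)$, and hence in $M_B\otimes D_0$ by Lemma \ref{lem:ghost}.
Since liftings restrict to liftings, $\Phi_N$ is a well-defined homomorphism.
A composition of liftings is a lifting of the composition, and the inclusion of $E$ is a lifting of the identity. In particular, $(\Phi^{-1})_N$ is inverse to $\Phi_N$.
\end{proof}

A projection $p\in N(A)$ is represented by a sequence of projections in the algebras $M_A\otimes\M_{d_k}$.
We say that $p$ has \textit{rank} $\alpha\in V(M_A)$ if all but finitely many of them have class $\alpha$.
This does not depend on the chosen sequence. Equivalent projections have the same rank, and ranks add over orthogonal sums.
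Since $P_k$ has rank one, $\langle e\otimes P\rangle$ has rank $[e]$ for every projection $e\in M_A$. Consequently,
\begin{equation}\label{eq:rank}
\langle e\otimes P\rangle\sim\langle e'\otimes P\rangle\ \text{ in } N(A)\quad\Longleftrightarrow\quad e\sim e'\ \text{ in } M_A ,
\end{equation}
where for the implication from right to left we tensor a partial isometry with $P$.

\begin{pro}\label{pro:standard}
For every projection $e\in M_A$, there is a projection $f\in M_B$ such that $\Phi_N\langle e\otimes P\rangle\sim\langle f\otimes P\rangle$ in $N(B)$.
\end{pro}
\begin{proof}
We may assume that $e\neq0$. Let $J_k:H_k\to H_{k+1}$ be the isometry $\epsilon_i\mapsto\epsilon_i$, and put $J:=\bigoplus_kJ_k\in\B(H)$.
Let $E_0\subset\B(H)$ be the C$^*$-algebra generated by $\pi(\Gamma)$, $J$ and the compact operators.
Let $E\subset M_A$ be generated by $1$ and $e\otimes E_0$, and take $\rho$, $W$ and $\psi$ as in Proposition \ref{pro:lift}.
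In this proof, $x_k\approx y_k$ means that $\|x_k-y_k\|\to0$.

Consider the representation $y\mapsto\rho(e\otimes y)$ of $E_0$.
On the essential subspace of the ideal of compact operators, it is a multiple of the identity representation. The multiplicity is infinite because $\rho$ is faithful and $\rho(E)\cap\K=\{0\}$.
So there is an isometry $Y:\ell^2\otimes H\to\ell^2$ such that
$$
\rho(e\otimes y)Y=Y(1\otimes y)\quad(y\in E_0),\qquad
\rho(e\otimes y)=Y(1\otimes y)Y^*\quad(y\text{ compact}).
$$
Put $Z:=\ell^2\otimes B$, $W_0:=Y^*W$ and $R:=W_0W_0^*$. Through our fixed identification, $W_0$ and $R$ are elements of $M_B$ acting on $Z\otimes H$.
For $y\in E_0$, the operator $(1\otimes y)W_0-W_0\psi(e\otimes y)$ is compact. Using this for $y$ and $y^*$, we see that
\begin{equation}\label{eq:commute}
[1\otimes y,R]\ \text{ is compact for all } y\in E_0 .
\end{equation}

Define isometries $\Xi_k:Z\to Z\otimes H\otimes\mathbb{C}^{d_k}$ by $\Xi_kz:=z\otimes\xi_k$, so that $\Xi_k\Xi_k^*=1\otimes P_k$. Put
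$$
a_k:=(W_0^*\otimes1)\Xi_k,\qquad p_k:=a_k^*a_k=\Xi_k^*(R\otimes1)\Xi_k\in M_B .
$$
Since $P_k$ is compact, $(\psi\otimes\id)(e\otimes P_k)=a_ka_k^*$. Thus $(a_ka_k^*)_k$ represents the projection $\Phi_N\langle e\otimes P\rangle$.
As $a_ka_k^*$ and $a_k^*a_k$ have the same non-zero spectrum, we get $p_k^2\approx p_k$.

We claim that $p_{k+1}\approx p_k$. The range of $\Xi_k$ lies in $Z\otimes H_k\otimes\mathbb{C}^{d_k}$. Hence
\begin{equation}\label{eq:escape}
\|c_k\Xi_k\|\to0\quad\text{for every } c\in(B\otimes\K)\otimes D ,
\end{equation}
as one sees first for elementary tensors. By \eqref{eq:P} and \eqref{eq:commute}, the commutator $[1\otimes P,R\otimes1]$ is such an element $c$. Therefore
\begin{equation}\label{eq:eigen}
(R\otimes1)\Xi_k\approx(1\otimes P_k)(R\otimes1)\Xi_k=\Xi_kp_k .
\end{equation}
Put $F_k:=1\otimes J^*\otimes J_k^*$ and $\mu_k:=(d_k/d_{k+1})^{1/2}$. Then $F_k\Xi_{k+1}=\mu_k\Xi_k$.
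By \eqref{eq:commute} for $y=J^*$ and \eqref{eq:escape}, we have $F_k(R\otimes1)\Xi_{k+1}\approx(R\otimes1)F_k\Xi_{k+1}$. Using \eqref{eq:eigen} twice, we obtain
$$
\mu_k\Xi_kp_{k+1}=F_k\Xi_{k+1}p_{k+1}\approx F_k(R\otimes1)\Xi_{k+1}\approx\mu_k(R\otimes1)\Xi_k\approx\mu_k\Xi_kp_k .
$$
Since $\mu_k>1/4$, the claim follows.

Choose projections $p_k'\in M_B$ with $p_k'\approx p_k$. There is $k_0$ such that $\|p_{k+1}'-p_k'\|<1$ for $k\geq k_0$.
Put $f:=p_{k_0}'$. Close projections are unitarily equivalent, so there are unitaries $u_k\in M_B$ with $u_kfu_k^*=p_k'$ for $k\geq k_0$.
Let $U\in M_B$ be the block diagonal operator on $Z\otimes H$ which is $u_k\otimes1$ on $Z\otimes H_k$ for $k\geq k_0$ and zero on the other blocks. Put
$$
w:=(W_0^*U\otimes1)(f\otimes P).
$$
Then $w\in\G(M_B)$ by Lemma \ref{lem:ghost} (iv), and $w_k=a_ku_kf\Xi_k^*$ for $k\geq k_0$. Hence
\begin{align*}
w_k^*w_k&=\Xi_kfu_k^*p_ku_kf\Xi_k^*\approx\Xi_kf\Xi_k^*=f\otimes P_k,\\
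w_kw_k^*&=a_kp_k'a_k^*\approx(a_ka_k^*)^2\approx a_ka_k^* .
\end{align*}
So $\langle w\rangle$ implements the required equivalence.
\end{proof}

\section{Hilbert modules}\label{sec:Modules}

This section combines Proposition \ref{pro:standard} with an index computation. For $x\in M_A$, put
$$
x^\sharp:=x\otimes P+1\otimes(1-P)=1+(x-1)\otimes P\in M_A\otimes D .
$$
The map $x\mapsto x^\sharp$ preserves products and adjoints.
If $q(x)$ is unitary, then so is each $q(x^\sharp_k)$, and $\delta(x^\sharp_k)=\delta(x)$ because $P_k$ has rank one.

\begin{lem}\label{lem:isometry}
Let $v\in M_A$ be an isometry. For all large $k$ there are isometries $t_k\in M_B\otimes\M_{d_k}$ such that
$q(t_k)=(\Phi\otimes\id)(q(v^\sharp_k))$ and such that $(1-t_kt_k^*)_k$ represents $\Phi_N\langle(1-vv^*)\otimes P\rangle$.
\end{lem}
\begin{proof}
Put $x:=(v-1)\otimes P\in\G(M_A)$. Then
$$
x^*x+x+x^*=0,\qquad xx^*+x+x^*=-(1-vv^*)\otimes P .
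$$
Take a lifting $\psi$ on some $E$ with $x\in\G(E)$, and put $T:=1+(\psi\otimes\id)(x)$.
By Proposition \ref{pro:functor}, $\|T_k^*T_k-1\|\to0$, and $(1-T_kT_k^*)_k$ represents $\Phi_N\langle(1-vv^*)\otimes P\rangle$.
Moreover $q(T_k)=(\Phi\otimes\id)(q(v^\sharp_k))$ is an isometry, so $T_k^*T_k-1$ is compact.
Hence $t_k:=T_k(T_k^*T_k)^{-1/2}$ has the stated properties.
\end{proof}

\begin{thm}\label{thm:monoid}
Let $A$ and $B$ be separable nuclear C$^*$-algebras, and let $\Phi:Q_A\to Q_B$ be an isomorphism.
Then there is an isomorphism of monoids $\kappa_\Phi:V(M_A)\to V(M_B)$, depending functorially on $\Phi$, with the following properties. \ \\
(i) If $e_0,e_1\in M_A$ are projections with compact difference, then there are projections $f_0,f_1\in M_B$ with compact difference such that
$$
[f_0]=\kappa_\Phi[e_0],\qquad [f_1]=\kappa_\Phi[e_1],\qquad [f_0:f_1]=\Phi_0[e_0:e_1].
$$
(ii) We have $\kappa_\Phi(V(A))=V(B)$ and $\Phi_0(K_0(A)_+)=K_0(B)_+$.
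\end{thm}
\begin{proof}
For a projection $e\in M_A$, put $\kappa_\Phi[e]:=[f]$, where $f$ is given by Proposition \ref{pro:standard}. This is well-defined by \eqref{eq:rank}.
It is additive because $\kappa_\Phi[e]$ is the rank of $\Phi_N\langle e\otimes P\rangle$.
It is functorial by Proposition \ref{pro:functor}, and in particular $\kappa_{\Phi^{-1}}$ is its inverse.

(i) The elements $v_i:=1+e_i\otimes(s-1)$ of $M_A$ are isometries with $1-v_iv_i^*=e_i\otimes(1-ss^*)$.
These projections have the same classes and the same essential codimension as the $e_i$. So $\delta(v_1^*v_0)=[e_0:e_1]$ by (E1).
Apply Lemma \ref{lem:isometry} to $v_i$, obtaining isometries $t_{i,k}$. Fix a large $k$ and put $f_i:=1-t_{i,k}t_{i,k}^*$. Then $[f_i]=\kappa_\Phi[e_i]$. Since
$$
q(f_i)=(\Phi\otimes\id)\bigl(q(e_i\otimes(1-ss^*)\otimes P_k)\bigr)
$$
does not depend on $i$, the difference $f_0-f_1$ is compact. By (E1),
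$$
[f_0:f_1]=\delta(t_{1,k}^*t_{0,k})=\Phi_0\bigl(\delta((v_1^*v_0)^\sharp_k)\bigr)=\Phi_0[e_0:e_1].
$$
It remains to identify $M_B\otimes\M_{d_k}$ with $M_B$.

(ii) Apply (i) with $e_0$ compact and $e_1=0$. Then $f_1=0$, so $f_0$ is compact and its class in $K_0(B)$ is $\Phi_0[e_0]$.
The reverse inclusions follow by considering $\Phi^{-1}$.
\end{proof}

Stable AF algebras are classified by their ordered $K_0$-groups \cite{Ell2}. Hence we obtain one half of Theorem B.

\begin{cor}
Separable AF algebras with isomorphic stable coronas are stably isomorphic.
\end{cor}

\section{Rigidity of stable coronas}\label{sec:Rigidity}

It remains to read off the Elliott invariant from Theorem \ref{thm:monoid}.
A classifiable C$^*$-algebra is either purely infinite or stably finite (see \cite{Ror}).
Let $A$ be classifiable and stably finite, and let $T(A)$ be its cone of densely defined lower semicontinuous traces.
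Normalizing on a non-zero positive element of the Pedersen ideal gives a compact metrizable base $\Delta_A$ of $T(A)$.
Let $\Aff(\Delta_A)$ be the space of continuous real affine functions, and let $\chi_A:K_0(A)\to\Aff(\Delta_A)$ be the pairing with traces.
Let $L_A$ be the semigroup of lower semicontinuous affine functions $\Delta_A\to(0,\infty]$, and put $C_A:=L_A\cap\Aff(\Delta_A)$.

Each trace $\tau\in\Delta_A$ extends canonically to a lower semicontinuous trace on $M_A$.
For a projection $e$ over $M_A$, put $\widehat{e}(\tau):=\tau(e)$. This function is lower semicontinuous and affine.
We need two known results.

\begin{itemize}
\item[(K1)] The map $[e]\mapsto\widehat{e}$ is an isomorphism of semigroups from $V(M_A)\setminus V(A)$ onto $L_A$.
Indeed, $A$ has stable rank one \cite{Ror}, \cite{FLL}, so $V(M_A)$ is the Cuntz semigroup of $A$ by \cite[Theorem 3]{CEI}.
Its compact elements form $V(A)$ by \cite{BC}, and its non-compact elements are described in \cite[Section 6]{ERS}.
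\item[(K2)] Two stably finite classifiable C$^*$-algebras are stably isomorphic if there are isomorphisms of their $K_0$-groups, their $K_1$-groups and their topological cones of traces that are compatible with the pairings.
See \cite{GLN}, \cite{EGLN}, \cite{TWW} and \cite{CETWW} for algebras whose stabilizations contain non-zero projections, and \cite{GL} and \cite{CE} for the stably projectionless case.
\end{itemize}

\begin{lem}\label{lem:pairing}
Let $A$ be classifiable and stably finite. \ \\
(i) An element $g\in L_A$ belongs to $C_A$ if and only if for every $h\in L_A$ there are $n\in\mathbb{N}$ and $h'\in L_A$ with $g+h'=nh$. \ \\
(ii) If $e_0,e_1\in M_A$ are projections with compact difference and $\widehat{e}_0,\widehat{e}_1\in C_A$, then $\chi_A[e_0:e_1]=\widehat{e}_0-\widehat{e}_1$. \ \\
(iii) Every element of $K_0(A)$ equals $[e_0:e_1]$ for some non-compact projections $e_0$ and $e_1$ as in (ii).
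\end{lem}
\begin{proof}
(i) Every $h\in L_A$ has a strictly positive minimum. So if $g\in C_A$, then $nh-g\in L_A$ for large $n$.
Conversely, take $h=1$. Then $g=n-h'$ is finite and upper semicontinuous.

(ii) For $\tau\in\Delta_A$, let $I$ be the closed ideal of $M_A$ generated by the positive elements of finite trace.
It contains $A\otimes\K$, $e_0$ and $e_1$, and $\tau$ is densely defined on it. The formula follows from (E2) and the naturality of the pairing.

(iii) By (K1), there is a non-compact projection $h\in M_A$ with $\widehat{h}=1$. The hereditary subalgebra $A_0:=h(A\otimes\K)h$ is full and non-unital.
So every element of $K_0(A)=K_0(A_0)$ equals $[e_0:e_1]$ for projections $e_i\in(A_0+\mathbb{C}h)\otimes\M_n$ with $e_0-e_1\in A_0\otimes\M_n$.
The functions of $e_i$ and $h\otimes1-e_i$ are lower semicontinuous and have sum $n$, so both are continuous.
Now replace $e_i$ by $e_i\oplus h$, and identify $M_A\otimes\M_{n+1}$ with $M_A$.
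\end{proof}

The next theorem completes the proof of Theorem B.

\begin{thm}\label{thm:main}
Let $A$ and $B$ be classifiable C$^*$-algebras. Then $Q_A\cong Q_B$ if and only if $A\otimes\K\cong B\otimes\K$.
\end{thm}
\begin{proof}
Only the forward implication needs proof. Let $\Phi:Q_A\to Q_B$ be an isomorphism.
It induces $\Phi_0:K_0(A)\cong K_0(B)$ and an isomorphism $K_1(A)\cong K_1(B)$.
By Theorem \ref{thm:monoid} (ii) we have $V(A)\cong V(B)$, so $A\otimes\K$ has an infinite projection if and only if $B\otimes\K$ has one.
In that case both algebras are purely infinite, and the Kirchberg-Phillips theorem \cite{Ph} applies.

Assume that both are stably finite. By (K1) and Theorem \ref{thm:monoid} (ii), $\kappa_\Phi$ restricts to a semigroup isomorphism $L_A\to L_B$.
It maps $C_A$ onto $C_B$ by Lemma \ref{lem:pairing} (i). Taking differences, we obtain a group isomorphism
$$
\Lambda:\Aff(\Delta_A)\to\Aff(\Delta_B).
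$$
If $g\geq0$, then $ng+1\in C_A$ for every $n$. So $n\Lambda(g)+\Lambda(1)>0$ for every $n$, and hence $\Lambda(g)\geq0$. The same holds for $\Lambda^{-1}$.
Being additive and positive, $\Lambda$ is real linear.
Since $T(A)$ is the cone of positive functionals on $\Aff(\Delta_A)$ with the weak$^*$ topology, $\Lambda$ is dual to an isomorphism of topological cones $T(B)\to T(A)$.

Let $x\in K_0(A)$, and write $x=[e_0:e_1]$ as in Lemma \ref{lem:pairing} (iii).
Take $f_0$ and $f_1$ from Theorem \ref{thm:monoid} (i). Then $\widehat{f}_i=\Lambda(\widehat{e}_i)\in C_B$, and Lemma \ref{lem:pairing} (ii) gives
$$
\chi_B(\Phi_0(x))=\widehat{f}_0-\widehat{f}_1=\Lambda(\widehat{e}_0-\widehat{e}_1)=\Lambda(\chi_A(x)).
$$
Therefore $A\otimes\K\cong B\otimes\K$ by (K2).
\end{proof}

Theorem \ref{thm:monoid} also distinguishes automorphisms. An automorphism $\alpha$ of $\mathcal{W}\otimes\K$ multiplies the trace by a constant $\lambda(\alpha)>0$, and it induces an automorphism $\overline{\alpha}$ of $Q_{\mathcal{W}}$.
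Nawata \cite{Na} proved that two automorphisms with the same constant $\lambda\neq1$ are outer conjugate.

\begin{cor}
Let $\alpha$ and $\beta$ be automorphisms of $\mathcal{W}\otimes\K$ with $\lambda(\alpha)\neq1$.
Then $\alpha$ and $\beta$ are outer conjugate if and only if $\overline{\alpha}$ and $\overline{\beta}$ are outer conjugate on $Q_{\mathcal{W}}$.
\end{cor}
\begin{proof}
An outer conjugacy clearly passes to the corona. For the converse, note that $V(M_{\mathcal{W}})=[0,\infty]$ by (K1).
The automorphisms of this monoid are the multiplications by positive numbers, so $\Phi\mapsto\kappa_\Phi$ is a homomorphism $\mathrm{Aut}(Q_{\mathcal{W}})\to\mathbb{R}_+^\times$.
It sends $\overline{\alpha}$ to $\lambda(\alpha)$, because the extension of $\alpha$ to $M_{\mathcal{W}}$ is a lifting.
Suppose that $\Phi=\mathrm{Ad}(q(u))$ is inner. Then $x\mapsto uxu^*$ is a lifting.
For a projection $e\in M_{\mathcal{W}}$ and $y:=(u\otimes1)(e\otimes P)$, we have $\langle yy^*\rangle=\Phi_N\langle e\otimes P\rangle$, and $\langle y^*y\rangle=\langle e\otimes P\rangle$ by Lemma \ref{lem:ghost} (iii).
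Hence $\kappa_\Phi$ is the identity.
Thus outer conjugacy of $\overline{\alpha}$ and $\overline{\beta}$ forces $\lambda(\alpha)=\lambda(\beta)$, and Nawata's theorem finishes the proof.
\end{proof}

In Proposition \ref{pro:standard} we only compared single projections, for which closeness implies unitary equivalence. This is why classification theorems enter the last step, and it leaves the following question.

\begin{que}\label{que:general}
Does ZFC prove that any two separable nuclear C$^*$-algebras with isomorphic stable coronas are stably isomorphic?
\end{que}

\end{document}
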